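\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{df}{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\g}{\mathfrak g}
\newcommand{\pp}{\mathfrak p}
\newcommand{\om}{\omega}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSU}{\operatorname{PSU}}

\begin{document}
\title{First order rigidity of parabolic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homogeneous model of a parabolic geometry has automorphisms which agree
with the identity to first order at a point. We prove that, for every
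regular parabolic geometry of simple type, such an automorphism forces the
curvature to vanish on an open set. So does every sequence of isomorphisms
whose 1-jets converge at one point, unless a subsequence converges smoothly.
Hence the automorphism group of a nowhere flat geometry acts properly on the
frame bundle. In the analytic category we bound the nonlinear part of an
isomorphism by its linear part. This extends the Beloshapka--Loboda theorem,
and a form of Vitushkin's germ theorem, from real hypersurfaces to all these
geometries, in particular to free CR distributions. The former theorem is
also proved for all analytic CR manifolds whose model quadric has a simple
symmetry algebra.
\end{abstract}

\maketitle

\section{Introduction}

The automorphisms of a real hyperquadric are determined by their 2-jets at a
point, and 1-jets do not suffice. Beloshapka \cite{Be} and Loboda \cite{Lo}
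discovered that this never happens for another analytic Levi nondegenerate
hypersurface. Unless the germ is spherical, an automorphism is determined
by its differential on the complex tangent space. Uniform versions of this
fact are the basis of Vitushkin's theorem, by which local equivalences of
non-spherical strictly pseudoconvex hypersurfaces extend to neighbourhoods
of a fixed size \cite{Vi}. In higher codimension the behaviour of the jets
is much more complicated, cf.\ \cite{GM}.

Schmalz and Slov\'ak \cite{SS} showed that the generic CR manifolds of CR
dimension $n$ and codimension $n^2$, the free CR distributions, are
parabolic geometries. They wrote down the nonlinear automorphisms of the
homogeneous quadric and found the obstruction to flatness. It is natural to
ask whether any of these automorphisms survives when the obstruction is not
identically zero. The same question makes sense for each parabolic
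geometry, and it has a long history. It was treated by Nagano and Ochiai
for projective structures \cite{NO}, by Frances and Melnick for conformal
ones \cite{FM}, and for further types by \v Cap and Melnick \cite{CM} and by
Melnick and Neusser \cite{MN}. The most general results known to us are due
to Kruglikov and The \cite{KT}. They prove that an infinitesimal
automorphism is determined by its 1-jet at each point where the harmonic
curvature is nonzero. At the zeros of the curvature they obtain this for
torsion-free geometries, parabolic contact geometries and several other
classes. As far as we know, the general case has remained open. All these
papers concern flows. For arbitrary sequences of automorphisms, the theorem
of Frances \cite{Fr}, which generalizes those of Ferrand, Obata and Schoen,
gives a complete answer in real rank one.

In this paper we settle the question for all regular parabolic geometries
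of simple type, and for sequences as well as for flows. The main result is
Theorem \ref{thm2}. If isomorphisms have convergent 1-jets at one point,
then either a subsequence converges smoothly, or the geometry is flat on an
open set adjacent to that point. Likewise, such a flat open set exists next
to each point where a nontrivial symmetry has a trivial 1-jet. If the
curvature has no zeros of infinite order, Theorem \ref{thm1} gives an
explicit estimate instead. Theorem \ref{thm3} applies the method to CR
manifolds with varying Levi form, where there is no parabolic geometry.

Our approach uses neither the classification of the geometries nor the
harmonic curvature. After rescaling, the curvature becomes a section of a
homogeneous bundle which is polynomial in two affine charts of the model.
Such a section extends to the whole flag variety, and regularity leaves no
room for global sections. We make this Borel--Weil argument precise by
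means of a lemma of Fernando and Kac. The holonomy sequences and the
$\SL(2)$-identity which carry the flatness along curves are taken from
\cite{NO,Fr,CM}.

\section{The homogeneous model and its polynomial sections}

\subsection{Conventions on parabolic geometries}
We follow \cite{CS}. Throughout,
$\g=\g_{-k}\oplus\dots\oplus\g_k$ is a graded real \emph{simple} Lie algebra
such that $\g_{-1}$ generates $\g_-$. Complex simple algebras, viewed as
real ones, are included. We write $\pp=\g_0\oplus\pp_+$ and
$\pp^-=\g_-\oplus\g_0$. Let $G$ be an open subgroup of $\Aut(\g)$ and
$P=G_0\ltimes\exp\pp_+$ the stabilizer of the filtration. The grading
element is $E$, and $\delta_r=\exp(-\log r\cdot E)$ acts on $\g_{-i}$ by
$r^i$. We fix a Cartan involution $\theta$ with $\theta E=-E$, and norms
refer to the associated inner product.

A \emph{geometry} means a smooth regular Cartan geometry
$(\pi\colon\G\to M,\om)$ of type $(G,P)$. Regularity says that the curvature
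function $\kappa$ has values in the $P$-submodule
$$
\W\subset\Lambda^2(\g/\pp)^*\otimes\g
$$
spanned by the eigenvectors of $E$ with \emph{positive} eigenvalues.
Normality will not be needed. Objects on a second geometry of the same type
carry a prime. A morphism and the local diffeomorphism which it covers
determine each other, and we denote both by the same letter. For connected
$M$, the automorphisms form a closed group of isometries of the Riemannian
metric defined by $\om$, and so they act properly on $\G$.

Let $\tilde X=\om^{-1}(X)$ and let $\exp(u,X)$ be the time one flow of
$\tilde X$ from $u\in\G$. For $p\in P$ and a morphism $f$ we have
\begin{equation}\label{exp}
\exp(up,X)=\exp(u,\Ad(p)X)\,p,\qquad f(\exp(u,X))=\exp(f(u),X).
\end{equation}
If $f(u)=u'p$, then $p$ is the \emph{holonomy} of $f$ in the frames $u,u'$.
The differential of $f$ in these frames is the action of $p$ on $\g/\pp$.
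If $p=a\exp Z$ with $a\in G_0$ and $Z\in\pp_+$, then its restriction to the
distribution $T^{-1}M$ is the action of $a$ on $\g_{-1}$.

\subsection{The nonlinear isotropy}

\begin{df}
An element $Z\in\pp_+$ is \emph{full} if $Z$ and $\pp^-$ generate the Lie
algebra $\g$.
\end{df}

If $\pp$ is a maximal parabolic subalgebra, every $Z\neq0$ is full. This is
the case for conformal, projective, quaternionic and hypersurface type CR
structures, and for the free CR distributions.

\begin{lem}\label{lem1}
Every nonzero $Z\in\g_k$ is full. The representation of $P$ on $\g/\pp$ has
closed image and kernel $\exp\g_k$. The representation of $G_0$ on $\g_{-1}$
is faithful, with closed image.
\end{lem}

\begin{proof}
If $0\ne Z\in\g_i$ commutes with $\pp_+$, then $U(\pp^-)Z=U(\g)Z$ is an
ideal, hence all of $\g$. So $Z$ is full and $i=k$.

An element of $G_0$ which is trivial on $\g_{-1}$ is trivial on $\g_1$ by
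duality, hence on $\g$. Suppose $\exp Z$ acts trivially on $\g/\pp$, and the
lowest nonzero component $Z_i$ of $Z$ has $i<k$. Then $[Z_i,\g_{-i-1}]=0$.
Invariance of the Killing form gives $[Z_i,\g_1]=0$, contrary to the first
paragraph. Clearly $\exp\g_k$ acts trivially. The images are closed because
both groups have finite index in real algebraic groups.
\end{proof}

The next lemma is due to Fernando and Kac, see \cite{Fe}. We recall the
short proof. A vector $S$ in a $\g$-module is \emph{$X$-finite} if
$\R[X]S$ has finite dimension.

\begin{lem}\label{lem2}
If $S$ is $X$-finite for all $X$ in a set which generates the Lie algebra
$\g$, then $U(\g)S$ has finite dimension.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the set of all $X$ for which $S$ is $X$-finite. Each
$X\in\mathcal F$ acts locally finitely on $U(\g)S$, since $\ad X$ does so on
$U(\g)$. Thus $e^{tX}$ is defined on $U(\g)S$, and it conjugates the action
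of $Y$ to that of $e^{t\ad X}Y$. So $\mathcal F$ is stable under
$e^{t\ad X}$, and its span is a subalgebra. Therefore $\mathcal F$ contains a
basis $X_1,\dots,X_m$ of $\g$, and $U(\g)S=\R[X_1]\cdots\R[X_m]S$ has finite
dimension.
\end{proof}

\subsection{Polynomial sections}
The formal sections of $G\times_P\W$ at the origin form the space
$$
\J=\{S\in\operatorname{Hom}(U(\g),\W):\ S(wA)=-A\cdot S(w)
\text{ for all }A\in\pp\}.
$$
It carries the compatible actions
\begin{equation}\label{act}
(X\cdot S)(w)=-S(Xw),\qquad (p\cdot S)(w)=p\cdot S(\Ad(p^{-1})w)
\end{equation}
of $\g$ and $P$. Each $S\in\J$ is determined by its restriction to
$U(\g_-)$. We call $S$ \emph{polynomial} if, for some $m$, it vanishes on all
products of more than $m$ elements of $\g_-$. For fixed $m$ these elements
form a $\pp^-$-submodule of finite dimension.

\begin{lem}\label{lem3}
Let $Z\in\pp_+$ be full. If $S\in\J$ and $\exp(Z)\cdot S$ are both
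polynomial, then $S=0$.
\end{lem}

\begin{proof}
The vector $S$ is $X$-finite for all $X$ in $\pp^-$ and in
$\Ad(\exp(-Z))\pp^-$. The subalgebra generated by these two contains $E$,
so it is graded. It also contains $\Ad(\exp(-Z))E$, whose component of
degree $i>0$ is $iZ_i$ plus brackets of the $Z_j$ with $j<i$. By induction it
contains $Z$, and so it equals $\g$. By Lemma \ref{lem2}, the module
$V=U(\g)S$ has finite dimension.

Evaluation at $1\in U(\g)$ is a $\pp$-homomorphism $V\to\W$. Each
irreducible summand of $V$ is generated over $\pp$ by the lowest eigenspace
of $E$. The lowest eigenvalue is not positive, because $E$ has trace zero.
All eigenvalues on $\W$ are positive, so the evaluation vanishes on $V$.
Hence $S(X_1\cdots X_l)=(-1)^l(X_l\cdots X_1\cdot S)(1)=0$.
\end{proof}

\section{The curvature near points of large holonomy}

\subsection{The jets of the curvature}
For $u\in\G$ we define a linear map $T_u$ from the tensor algebra of $\g$ to
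$\W$ by
$$
T_u(X_1\cdots X_l)=(\tilde X_1\cdots\tilde X_l\kappa)(u).
$$
It vanishes if and only if $\kappa$ has a zero of infinite order at $u$. The
second formula in \eqref{act} defines an action of $P$ on such maps, and the
following properties hold.
\begin{enumerate}
\item[(T1)] $T_{up}=p^{-1}\cdot T_u$, and $T'_{f(u)}=T_u$ for each germ of a
morphism $f$.
\item[(T2)] $T_u(wA)=-A\cdot T_u(w)$ for $A\in\pp$.
\item[(T3)] $T_u(w(XY-YX-[X,Y])w')$ is a quadratic form, independent of $u$,
in finitely many values of $T_u$. It vanishes if $X\in\pp$.
\end{enumerate}
The first two express the equivariance of $\om$ and $\kappa$. The third
follows from the Leibniz rule and the structure equation
$[\tilde X,\tilde Y]=\om^{-1}([X,Y]-\kappa(X,Y))$.

Fix a basis of $\g_-$ and let $|T_u|_l$ be the maximum of $|T_u(w)|$ over
the words $w$ of length at most $l$ in this basis. By (T2) and (T3), we can
move the letters from $\pp$ to the right end of a word and remove them
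there. Thus the values of $T_u$ on \emph{all} words of length at most $l$ are
fixed linear functions of the values entering $|T_u|_l$. In particular,
$|T_{up}|_l$ and $|T_u|_l$ are comparable, uniformly for $p$ in a compact set.

We write $O(r_j^\infty)$ for sequences which are $O(r_j^N)$ for every $N$.

\begin{lem}\label{lem4}
Let $u_j\in\G$ and $u'_j\in\G'$ be relatively compact sequences, let
$r_j\to0$, and let $f_j$ be germs of morphisms with
$$
f_j(u_j\delta_{r_j})=u'_ja_j\exp Z_j,\qquad a_j\in G_0,\ Z_j\in\pp_+ .
$$
Suppose that $Z_j$ converges to a full element $Z$ and that, for some
$c,C>0$,
$$
\|\Ad(a_j)|_{\g_-}\|\le Cr_j^{c},\qquad \|\Ad(a_j^{\pm1})\|\le Cr_j^{-C}.
$$
Then $|T_{u_j}|_l$ and $|T'_{u'_j}|_l$ are $O(r_j^\infty)$ for every $l$.
\end{lem}

\begin{proof}
Put $S_j=T_{u_j\delta_{r_j}}$ and $S'_j=T'_{u'_ja_j}$. By (T1) we have
$S'_j=\exp(Z_j)\cdot S_j$, so $|S_j|_l$ and $|S'_j|_l$ are comparable for each
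$l$. The operators $\Ad(\delta_{r_j}^{\pm1})$ and $\Ad(a_j^{\pm1})$ are
bounded by powers of $r_j^{-1}$. It therefore suffices to show that
$|S_j|_l=O(r_j^\infty)$.

For a word $w$ of length $l$ in the basis of $\g_-$, property (T1) gives
\begin{equation}\label{tails}
|S_j(w)|\le C_l\,r_j^{l+1},\qquad |S'_j(w)|\le C_l\,r_j^{cl-N_0},
\end{equation}
with $N_0$ independent of $l$. The first estimate uses regularity.

Suppose the claim fails. Then $|S_j|_l\ge r_j^N$ along a subsequence, for
some $l$ and $N$. Choose $m\ge l$ with $m>N$ and $cm-N_0>N$, and put
$\epsilon_j=|S_j|_m$. Then $\epsilon_j\ge r_j^N$, and $\epsilon_j\to0$ by
\eqref{tails}. On each word in $\g_-$ of length greater than $m$, both $S_j$
and $S'_j$ are $o(\epsilon_j)$. So $S_j/\epsilon_j$ and $S'_j/\epsilon_j$ are
bounded on each word in $\g_-$, and hence on each word in $\g$. Along a
subsequence they converge on all words, to linear maps $S$ and $S'$.

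The quadratic forms in (T3) are $O(\epsilon_j^2)$. Thus $S$ and $S'$ factor
through $U(\g)$, and by (T2) they lie in $\J$. Both are polynomial,
$S'=\exp(Z)\cdot S$, and $|S|_m=1$. This contradicts Lemma \ref{lem3}.
\end{proof}

\subsection{Curvature of finite order}
For $a\in G_0$ let $\|a\|\ge1$ be the larger of the norms of $\Ad(a)$ and
$\Ad(a^{-1})$ on $\g_{-1}$. For $Z=Z_1+\dots+Z_k\in\pp_+$ put
$\langle Z\rangle=\max_i|Z_i|^{1/i}$.

\begin{thm}\label{thm1}
Let $K\subset\G$ and $K'\subset\G'$ be compact, and suppose that $\kappa$ has
no zero of infinite order in $K$. For each $\eta>0$ there is a constant $C$
with the following property. Let $f$ be a germ of a morphism with
$$
f(u)=u'a\exp Z,\qquad u\in K,\ u'\in K',\ a\in G_0,\ Z\in\pp_+ .
$$
If $\pp$ is maximal, or if $Z\in\g_k$, then
$\langle Z\rangle\le C\|a\|^{1+\eta}$.
\end{thm}

\begin{proof}
Otherwise there are such germs with
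$r_j^{-1}:=\langle Z_j\rangle\ge j\|a_j\|^{1+\eta}$. We have
$$
f_j(u_j\delta_{r_j})=u'_j(a_j\delta_{r_j})\exp\hat Z_j,\qquad
\hat Z_j=\Ad(\delta_{r_j}^{-1})Z_j,\quad \langle\hat Z_j\rangle=1 .
$$
A subsequence of $\hat Z_j$ converges to a nonzero element, which is full in
both cases. Since $\g_{-1}$ generates $\g_-$, the norm of
$\Ad(a_j\delta_{r_j})$ on $\g_-$ is at most a constant times
$\|a_j\|r_j\le r_j^{\eta/(1+\eta)}$. The norms of $\Ad(a_j^{\pm1})$ on $\g$
are bounded by a power of $\|a_j\|$. By Lemma \ref{lem4}, $T_u=0$ at a limit
point $u\in K$ of the $u_j$, a contradiction.
\end{proof}

\begin{cor}\label{cor1}
Let $M$ and $M'$ be real analytic geometries, with $M$ connected and not
flat. Then a germ of an isomorphism from $M$ to $M'$ is determined by its
1-jet, at every point of $M$. The germs whose 1-jets lie in a given compact
set of invertible jets extend to balls of a fixed radius.

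If $\pp$ is maximal, both statements hold with the 1-jet replaced by the
restriction of the differential to $T^{-1}M$.
\end{cor}

\begin{proof}
The curvature has no zeros of infinite order. If two germs have the same
data, their quotient $f$ satisfies $f(u)=u\exp Z$, with $Z\in\g_k$, or with
$Z\in\pp_+$ in the maximal case (Lemma \ref{lem1}). Theorem \ref{thm1}
applied to the iterates of $f$ shows that $jZ$ is bounded. So $Z=0$, and $f$
is the identity by \eqref{exp}.

If the data lie in a compact set, then by Lemma \ref{lem1} and Theorem
\ref{thm1} we may choose the frames $u$ so that the pairs $(u,f(u))$ lie in a
compact subset of $\G\times\G'$. The formula
$\exp(u,X)p\mapsto\exp(f(u),X)p$, with $X$ in a fixed small ball in $\g_-$,
then defines an analytic extension of $f$. It preserves the Cartan
connections by the identity theorem.
\end{proof}

\begin{cor}\label{cor2}
Let $M$ be compact, connected, real analytic and not flat, and let $\pp$ be
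maximal. If a group of automorphisms acts on $T^{-1}M$ with uniformly
bounded ratio of the largest and smallest singular values, then it is
relatively compact.
\end{cor}

\begin{proof}
Choose a compact $K\subset\G$ with $\pi(K)=M$ and a smooth density on $M$.
Each automorphism $f$ has Jacobian one at some point. Write
$f(u)=u'a\exp Z$ at this point, with $u,u'\in K$. The singular values of $a$
on $\g_{-1}$ are all comparable to one number $\lambda$. Those on $\g_{-i}$
are then comparable to $\lambda^i$, so the Jacobian is comparable to a fixed
positive power of $\lambda$. Thus $\|a\|$ is bounded, and so is $Z$ by Theorem
\ref{thm1}. The claim follows from the properness of the action on $\G$.
\end{proof}

\subsection{Flat open sets}
In the smooth category a zero of infinite order is not enough. We shall
spread it out along the flow lines of $\g_{-k}$.

A \emph{top triple} is an $\mathfrak{sl}(2)$-triple $(e,h,e^-)$ with
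$0\neq e\in\g_k$, $e^-\in\g_{-k}$ and $h=[e,e^-]$. It defines a homomorphism
$\SL(2,\R)\to G$. We call it \emph{unit} if $e^-=-\theta e$. The space $\g_-$
is stable under $\ad h$ and killed by $\ad e^-$. Hence
\begin{equation}\label{neg}
\text{the eigenvalues of $\ad h$ on $\g_-$ are not positive.}
\end{equation}
For unit triples, $\ad h$ is self-adjoint with integer eigenvalues bounded by
$\dim\g$, and $|h|^2=2|e|^2$. So the unit triples form a compact set.

The product $[[X,-\theta Y],Z]$ makes $\g_k$ a positive Jordan triple system.
The spectral theorem for such systems \cite[\S\S3, 11]{Loos} says that each
nonzero $Z\in\g_k$ can be written as
\begin{equation}\label{spec}
Z=t_1e_1+\dots+t_qe_q,\qquad t_1\ge\dots\ge t_q>0,\quad q\le\dim\g_k,
\end{equation}
where $(e_i,h_i,e_i^-)$ are mutually commuting unit triples. For the free CR
distributions this is the diagonalization of a Hermitian matrix. In
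particular, $Z$ belongs to the top triple $(Z,\sum h_i,\sum t_i^{-1}e_i^-)$.

Write $\lambda^h=\exp(\log\lambda\cdot h)$. For $s,t\ge0$ we have in
$\SL(2,\R)$
$$
\exp(te)\exp(se^-)=\exp\Bigl(\frac{s\,e^-}{1+ts}\Bigr)\,(1+ts)^h\,
\exp\Bigl(\frac{t\,e}{1+ts}\Bigr).
$$
Let $f$ be a morphism with $f(u)=u'b\exp(te)$, where $b\in P$ centralizes the
triple. As long as the curve $\exp(u,se^-)$ stays in the domain of $f$,
\begin{equation}\label{sl2}
f(\exp(u,se^-))=\exp\Bigl(u',\frac{s\,e^-}{1+ts}\Bigr)\,b\,(1+ts)^h\,
\exp\Bigl(\frac{t\,e}{1+ts}\Bigr).
\end{equation}
Indeed, multiply the left side by the inverse of the last three factors. The
resulting curve starts at $u'$. By the identity in $\SL(2,\R)$, the pullback
of $\om'$ along it is $e^-\,d(s/(1+ts))$. Compare \cite{CM}.

\begin{lem}\label{lem5}
Let $(e_j,h_j,e_j^-)$ be top triples converging to a top triple $(e,h,e^-)$.
Let $t_j\to\infty$ and $u_j\to u$, let $u'_j$ be relatively compact, and let
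$$
f_j(u_j)=u'_jb_j\exp(t_je_j).
$$
Suppose that $b_j\in G_0$ centralizes the $j$-th triple, that
$\|\Ad(b_j)|_{\g_-}\|\le1$, and that $\|\Ad(b_j^{\pm1})\|\le t_j^C$. If the
curves $\exp(u,se^-)$ and $\exp(u_j,se_j^-)$ exist for
$0\le s\le\epsilon$ and the latter lie in the domains of the $f_j$, then
$\kappa(\exp(u,se^-))=0$ for these $s$.
\end{lem}

\begin{proof}
With $r_j=t_j^{-1/k}$ we have
$f_j(u_j\delta_{r_j})=u'_j(b_j\delta_{r_j})\exp e_j$, and $e$ is full. By
Lemma \ref{lem4}, all derivatives of $\kappa'$ at $u'_j$ are $O(r_j^\infty)$.
Fix $s>0$. Since $s/(1+t_js)\le r_j^k$, Taylor's formula gives
$$
\kappa'\Bigl(\exp\Bigl(u'_j,\frac{s\,e_j^-}{1+t_js}\Bigr)\Bigr)
=O(r_j^\infty).
$$
By \eqref{sl2}, this value differs from $\kappa(\exp(u_j,se_j^-))$ by the
action of an element of $P$ which is bounded, together with its inverse, by
a power of $t_j$. So $\kappa(\exp(u_j,se_j^-))\to0$.
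\end{proof}

For a top triple, let $\sigma\in G$ be the image of
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Since
$[e^-,\g_-]=0$, the space $\Ad(\sigma)\g_-$ commutes with $e$.

\begin{lem}\label{lem6}
Suppose that $\kappa$ vanishes at $c(Y,s)=\exp(\exp(u,Y),se^-)$ for all $Y$
near $0$ in $\Ad(\sigma)\g_-$ and all $s\in[0,\epsilon]$. Then $\pi(u)$ lies in
the closure of a flat open set.
\end{lem}

\begin{proof}
Put $J(s)=\om\bigl(\frac{d}{d\lambda}\big|_0c(\lambda Y,s)\bigr)$. The
structure equation gives
$$
\dot J+[e^-,J]=\kappa(e^-,J)=0,
$$
so $J(s)=\Ad(\exp(-se^-))Y$. For $s\neq0$, the element $\exp(-se^-)\sigma$ of
$\SL(2,\R)$ is an upper triangular matrix times a lower unipotent one. The
first factor normalizes $\pp$ and the second fixes $\g_-$. Therefore
$\Ad(\exp(-se^-)\sigma)\g_-$ is complementary to $\pp$, and
$Y\mapsto\pi(c(Y,s))$ is a local diffeomorphism at $Y=0$. So the geometry is
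flat near $\pi(c(0,s))$ for every $s\in(0,\epsilon]$.
\end{proof}

\begin{thm}\label{thm2}
Let $M$ be a smooth regular parabolic geometry of simple type. Suppose that
$x\in M$ does not lie in the closure of a flat open set.
\begin{enumerate}
\item[(i)] A germ of an automorphism at $x$ with the 1-jet of the identity is
the identity. A germ of an infinitesimal automorphism with vanishing 1-jet
at $x$ is zero.
\item[(ii)] Let $f_j\colon U\to M'$ be morphisms on a neighbourhood $U$ of
$x$, and let $x_j\to x$. If the 1-jets of $f_j$ at $x_j$ converge to an
invertible jet, then a subsequence of $f_j$ converges to a morphism in the
$C^\infty$ topology near $x$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) The second claim follows from the first by passing to the flow. Let $f$
be a nontrivial germ with trivial 1-jet. By Lemma \ref{lem1} we have
$f(u)=u\exp e$ with $0\ne e\in\g_k$ for a frame $u$ over $x$. Complete $e$ to
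a top triple. For small $Y\in\Ad(\sigma)\g_-$ the frame $u_Y=\exp(u,Y)$
satisfies $f(u_Y)=u_Y\exp e$ by \eqref{exp}. By \eqref{sl2}, $f$ maps the
curve $\pi(\exp(u_Y,se^-))$, $0\le s\le\epsilon$, into itself. Here
$\epsilon$ is small and independent of $Y$. So all iterates of $f$ are
defined along this curve. Lemma \ref{lem5}, with $f_j=f^j$, $t_j=j$ and
$b_j=1$, shows that $\kappa$ vanishes on it. Now Lemma \ref{lem6} contradicts
the assumption on $x$.

(ii) We pass to subsequences without further notice. By Lemma \ref{lem1}
there are frames $u_j\to u$ over $x_j$ and $u'_j\to u'$ such that
$$
f_j(u_j)=u'_j\exp Z_j,\qquad Z_j\in\g_k .
$$
If $Z_j$ converges, then so does $f_j(u_j)$, and the claim follows from
\eqref{exp}. Suppose that $|Z_j|\to\infty$. We decompose
$Z_j=\sum_{i=1}^qt_{ij}e_{ij}$ as in \eqref{spec}. We may assume that $q$ is
fixed and that the unit triples converge. Then $t_{1j}\to\infty$.

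We first remove the terms with $i\ge2$, which may grow at other rates. Fix a
small $\epsilon>0$. Starting from $u_j$, follow the vector fields
$\om^{-1}(e_{ij}^-)$, $i=2,\dots,q$, for time $\epsilon$ each, and call the
end point $\hat u_j$. Since the triples commute, \eqref{sl2} applies in each
step and gives
$$
f_j(\hat u_j)=v'_j\,b_j\exp(t_{1j}e_{1j})\exp R_j,
$$
where
$$
b_j=\prod_{i\ge2}(1+\epsilon t_{ij})^{h_{ij}},\qquad
R_j=\sum_{i\ge2}\frac{t_{ij}}{1+\epsilon t_{ij}}\,e_{ij}.
$$
The frame $v'_j$ is reached from $u'_j$ along the corresponding fields, for
times at most $\epsilon$. The coefficients of $R_j$ are at most $1/\epsilon$.
So we may assume that $v'_j$ converges and that
$v_j=\hat u_j\exp(-R_j)$ converges to a frame $v$. The point $\pi(v)$ is at
distance $O(\epsilon)$ from $x$, and
$$
f_j(v_j)=v'_j\,b_j\exp(t_{1j}e_{1j}).
$$
The $\ad h_{ij}$ are self-adjoint. By \eqref{neg} and $t_{ij}\le t_{1j}$, the
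elements $b_j$ satisfy the assumptions of Lemma \ref{lem5} with respect to
the first triple.

Let $\sigma_j\to\sigma$ be the Weyl elements of the first triples. For small
$X\in\g_-$ put $Y_j=\Ad(\sigma_j)X$. This element commutes with $e_{1j}$, so
\eqref{exp} gives
$$
f_j(\exp(v_j,Y_j))=\exp(v'_j,\Ad(b_j)Y_j)\,b_j\exp(t_{1j}e_{1j}).
$$
The element $\sigma_j$ is orthogonal and commutes with $b_j$. Hence
$|\Ad(b_j)Y_j|=|\Ad(b_j)X|\le|X|$, and the frames $\exp(v'_j,\Ad(b_j)Y_j)$
are relatively compact. Thus Lemma \ref{lem5} applies at the frames
$\exp(v_j,Y_j)$, on an interval of parameters $s$ which is independent of the
small element $X$. By Lemma \ref{lem6}, $\pi(v)$ lies in the closure of a
flat open set. Letting $\epsilon\to0$, we obtain the same for $x$, a
contradiction.
\end{proof}

\begin{cor}\label{cor3}
If a connected regular parabolic geometry of simple type is not flat on any
open set, then its automorphism group acts freely and properly on the
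bundle of linear frames.
\end{cor}

\begin{proof}
The action is free by (i). The proof of (ii) shows that the holonomies
$\exp Z_j$ are bounded, and the action on $\G$ is proper.
\end{proof}

\section{CR manifolds of higher codimension}

\subsection{Free CR distributions}
By \cite[Theorem 1]{SS}, a free CR distribution $D$ of CR dimension $n>1$
carries a canonical regular geometry of type $(\PSU(n+1,n),P)$, whose
morphisms are the local CR diffeomorphisms. It is flat exactly when the
fundamental invariants of \cite{SS} vanish. The group $P$ is the stabilizer
of an isotropic $n$-plane, so $\pp$ is maximal. Corollaries \ref{cor1} and
\ref{cor3} therefore give the following.

\begin{cor}
Let $M$ be a connected free CR manifold. If its fundamental invariants do not
vanish on any open set, then the CR automorphism group acts freely and
properly on the frame bundle.

If $M$ is real analytic and not flat, then at every point $x$ the stability
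group embeds into $\operatorname{GL}(D_x)$. Moreover, a local CR equivalence
from $M$ to a real analytic free CR manifold extends to a ball whose radius
depends only on compact sets containing the point and its image, and on
bounds for $df|_{D_x}$ and its inverse.
\end{cor}

\subsection{Varying Levi forms}
Let $H$ be an $\R^d$-valued Hermitian form on $\C^n$ whose components are
linearly independent and have no common kernel. Consider the quadric
$$
Q=\{(z,w)\in\C^n\times\C^d:\ \Im w=H(z,\bar z)\}.
$$
We give $z$ and $w$ the weights $1$ and $2$. This grades the algebra $\g$ of
infinitesimal automorphisms of $Q$, and $\pp$ is the isotropy algebra of the
origin. We assume that $\g$ is simple, so that $k=2$. Such quadrics are
classified in \cite{MeN}. They include the hyperquadrics and the Shilov
boundaries of all irreducible bounded symmetric domains of non-tube type, and
in these cases $\pp$ is maximal. A perturbation of $Q$ will usually have
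Levi forms of other types at nearby points, so Section 3 does not apply
to it.

\begin{thm}\label{thm3}
Let $M$ be a real analytic generic submanifold whose model quadric $Q$ at
$x$ has a simple symmetry algebra. Suppose that the germ $(M,x)$ is not
equivalent to $(Q,0)$. Then the germs of biholomorphisms preserving $(M,x)$
are determined by their 1-jets. If $\pp$ is maximal, they are determined by
their differentials on the complex tangent space at $x$.
\end{thm}

\begin{proof}
Let $\mathcal V$ be the space of polynomial holomorphic vector fields, and
$\Gamma$ the space of polynomial sections of the normal bundle of $Q$. Both
are graded $\g$-modules. The normal component of the real part defines the
Chern--Moser operator $L\colon\mathcal V\to\Gamma$. It is a homomorphism of
modules with kernel $\g$. Put $\mathcal H=\Gamma/L\mathcal V$.

We claim that $\mathcal H$ has no nonzero submodule of finite dimension.
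Multiplication by $i$ identifies the normal bundle with the quotient of $TQ$
by the complex tangent bundle. So $\Gamma$ is the graded dual of
$U(\g)\otimes_{U(\pp)}\g_2$. After complexification, the latter is a highest
weight module whose highest weight is the highest root, or a sum of two such
modules if $\g$ is complex. An irreducible module of finite dimension is
determined by its infinitesimal character. Hence the only composition
factors of finite dimension are the simple ideals of $\g\otimes\C$, each
occurring once. But $L$ is nonzero on the submodule $i\g\subset\mathcal V$,
so $L\mathcal V$ already contains a copy of $\g$. This proves the claim.

Write $M$ as $\Im w=H(z,\bar z)+F(z,\bar z,\Re w)$, with $x=0$. We view $F$ as
a formal section of the normal bundle. Its lowest homogeneous term $F_m$ has
degree $m\ge1$. If $F_m\in L\mathcal V$, a polynomial change of coordinates
removes it. If this can be repeated indefinitely, then $M$ is formally
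equivalent to $Q$. But formal equivalences of finitely nondegenerate analytic
generic submanifolds of finite type converge \cite{BER}. So we may assume
that the class $[F_m]\in\mathcal H$ is nonzero.

Let $\Phi\ne\operatorname{id}$ be an automorphism whose differential is the
identity on the complex tangent space. Its weighted homogeneous part of
degree zero preserves $Q$ and fixes $z$, so it is the identity. Thus
$\Phi=\exp V$ for a formal vector field $V=V_l+V_{l+1}+\cdots$ with $l\ge1$
and $V_l\neq0$. The field $V$ is tangent to $M$. Indeed, the conditions for
$\exp tV$ to preserve a finite jet of $M$ are polynomial in $t$, and they hold
for all integers $t$.

Expand the tangency condition
$$
(\Re V)(\Im w-H-F)\big|_{\Im w=H+F}=0
$$
in powers of $F$. It takes the form $LV+B(V,F)+\cdots=0$, where $B$ is
bilinear and graded, and the omitted terms have degree at least $l+2m$. For
$V\in\g$, the operator $B(V,\cdot)$ is a fixed nonzero multiple of the Lie
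derivative on normal sections. The terms of degree $l$ give $V_l\in\g$. The
terms of degree $l+m$ give $LV_{l+m}+B(V_l,F_m)=0$, that is,
$V_l\cdot[F_m]=0$.

If $\pp$ is maximal, $V_l$ is full. If the 1-jet of $\Phi$ is trivial, then
$V_l$ has no linear terms, so it lies in $\g_2$ and is full by Lemma
\ref{lem1}. The vector $[F_m]$ is also $X$-finite for all $X\in\pp^-$, because
$\pp^-$ does not raise degrees. By Lemma \ref{lem2} it generates a submodule of
finite dimension. This contradicts the claim.
\end{proof}

\subsection{Concluding remarks and a conjecture}
Simplicity of $\g$ cannot be dropped from our theorems, as the product of a
flat and a non-flat geometry shows. If $\pp$ is not maximal, the differential
on $T^{-1}M$ need not determine an automorphism, since some of the non-flat
homogeneous geometries in \cite{KTgap} have isotropy in $\pp_+$. For smooth
geometries with maximal $\pp$, Theorem \ref{thm1} shows that the curvature
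vanishes to infinite order at each point where a nontrivial automorphism has
holonomy in $\exp\pp_+$. We have produced a flat open set only for holonomy
in $\exp\g_k$.

The following example shows that the assumption on the 1-jets in Theorem
\ref{thm2} is needed. Let $n,m\ge2$, let $z\in\C^n$ be a column, let $W$ be a
complex $n\times n$ matrix, and let $E_{nn}$ be the last diagonal matrix unit.
The manifold
$$
M:\qquad \frac{W-W^*}{2i}=zz^*+|z_1|^{2m}E_{nn}
$$
is free at every point. It is not flat. Otherwise we could compose an
equivalence with automorphisms of $Q$ to make it the identity below degree
$2m-2$, and this would show that $|z_1|^{2m}E_{nn}\in L\mathcal V$. Restrict
the last diagonal entry of this relation to the points where only $z_1$ and
$W_{11}$ are nonzero. It says that $|z_1|^{2m}$ is the imaginary part of a
holomorphic polynomial on $\Im W_{11}=|z_1|^2$, which is false for $m\ge2$.

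The maps $(z,W)\mapsto(az,aWa^*)$ preserve $M$ for all invertible diagonal $a$
with $|a_n|=|a_1|^m$. So the stability group of the origin is not compact,
and it contains contractions. For $n\ge3$, the quotient of $M\setminus\{0\}$
by one such contraction is a compact non-flat free CR manifold. Its
automorphism group is not compact, since $a_2$ may still be chosen freely.
Quotients of this kind were used by Frances \cite{Fr2} in conformal
geometry. Thus the quasiconformality assumption in Corollary \ref{cor2}
is needed for abstract manifolds. We conjecture that it is superfluous for
compact free CR submanifolds of $\C^{n+n^2}$.

\begin{thebibliography}{99}

\bibitem{BER} M.S. Baouendi, P. Ebenfelt, L.P. Rothschild, Convergence and
finite determination of formal CR mappings, J. Amer. Math. Soc. 13 (2000),
697--723.

\bibitem{Be} V.K. Beloshapka, On the dimension of the group of automorphisms
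of an analytic hypersurface, Math. USSR Izv. 14 (1980), 223--245.

\bibitem{CM} A. \v Cap, K. Melnick, Essential Killing fields of parabolic
geometries, Indiana Univ. Math. J. 62 (2013), 1917--1953.

\bibitem{CS} A. \v Cap, J. Slov\'ak, Parabolic Geometries I: Background and
General Theory, Math. Surveys Monogr. 154, Amer. Math. Soc., 2009.

\bibitem{Fe} S.L. Fernando, Lie algebra modules with finite-dimensional
weight spaces I, Trans. Amer. Math. Soc. 322 (1990), 757--781.

\bibitem{Fr} C. Frances, Sur le groupe d'automorphismes des g\'eom\'etries
paraboliques de rang 1, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 741--764.

\bibitem{Fr2} C. Frances, About pseudo-Riemannian Lichnerowicz conjecture,
Transform. Groups 20 (2015), 1015--1022.

\bibitem{FM} C. Frances, K. Melnick, Formes normales pour les champs
conformes pseudo-riemanniens, Bull. Soc. Math. France 141 (2013), 377--421.

\bibitem{GM} J. Gregorovi\v c, F. Meylan, Construction of counterexamples to
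the 2-jet determination Chern--Moser theorem in higher codimension, Math.
Res. Lett. 29 (2022), arXiv:2010.10220.

\bibitem{KTgap} B. Kruglikov, D. The, The gap phenomenon in parabolic
geometries, J. Reine Angew. Math. 723 (2017), 153--215.

\bibitem{KT} B. Kruglikov, D. The, Jet-determination of symmetries of
parabolic geometries, Math. Ann. 371 (2018), 1575--1613.

\bibitem{Lo} A.V. Loboda, On local automorphisms of real analytic
hypersurfaces, Math. USSR Izv. 18 (1982), 537--559.

\bibitem{Loos} O. Loos, Bounded Symmetric Domains and Jordan Pairs, Lecture
notes, University of California, Irvine, 1977.

\bibitem{MeN} C. Medori, M. Nacinovich, Classification of semisimple
Levi--Tanaka algebras, Ann. Mat. Pura Appl. 174 (1998), 285--349.

\bibitem{MN} K. Melnick, K. Neusser, Strongly essential flows on irreducible
parabolic geometries, Trans. Amer. Math. Soc. 368 (2016), 8079--8110.

\bibitem{NO} T. Nagano, T. Ochiai, On compact Riemannian manifolds admitting
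essential projective transformations, J. Fac. Sci. Univ. Tokyo Sect. IA
Math. 33 (1986), 233--246.

\bibitem{SS} G. Schmalz, J. Slov\'ak, Free CR distributions, Cent. Eur. J.
Math. 10 (2012), 1896--1913.

\bibitem{Vi} A.G. Vitushkin, Real-analytic hypersurfaces in complex
manifolds, Russian Math. Surveys 40:2 (1985), 1--35.

\end{thebibliography}
\end{document}
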